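\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\title[Determinantal processes with prescribed first intensity]
{Determinantal point processes in the plane\\ with prescribed first intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the determinantal point processes associated to Hilbert spaces of entire functions in which zeros can be divided out, such as weighted Fock spaces or polynomials of bounded degree. We prove that every infinite measure on $\C$ which does not concentrate on polynomially small disks is the first intensity of exactly one such process. No symmetry, regularity or lower bound is assumed, and the measure may be singular. Furthermore, the process depends continuously on its first intensity. Thus, for planar Coulomb gases at $\beta=2$ with arbitrary weights, convergence of the rescaled one-point function to such a measure implies convergence of all local statistics. As an application, we show that Donaldson's $\nu$-balanced metrics on the sphere converge in total variation for every absolutely continuous $\nu$.
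\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a large family of determinantal point processes in the complex plane is classified by the first intensity. Recall that a random discrete set $\Lambda\subset\C$ is \textit{determinantal}, with kernel $K$ and reference measure $\mu$, if its correlation measures are
\[
 \det\bigl(K(z_i,z_j)\bigr)_{1\leq i,j\leq k}\,d\mu(z_1)\cdots d\mu(z_k),\qquad k\geq1
\]
(see \cite{HKPV}). The case $k=1$ is the \textit{first intensity}
\begin{equation}\label{eq:sigma}
 d\sigma(z)=K(z,z)\,d\mu(z).
\end{equation}

We have two families in mind. In the first one $K$ is the reproducing kernel of a Fock space, the space of all entire functions in $L^2(\mu)$. In the second one $K$ is the kernel of the polynomials of degree less than $N$ in $L^2(\mu)$. The process is then the \textit{polynomial ensemble}, or Coulomb gas at $\beta=2$, whose $N$ points have law proportional to
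\begin{equation}\label{eq:gas}
 \prod_{i<j}|z_i-z_j|^2\,d\mu(z_1)\cdots d\mu(z_N).
\end{equation}

Lamberti and Massaneda \cite{LM} studied the process $\Lambda_\phi$ of the Fock space with a doubling subharmonic weight $\phi$. They proved that $\Lambda_\phi$ is almost surely separated exactly when the density of its first intensity belongs to $L^3(\C)$. So a fine property of the configuration can be read from the mean distribution, and one may ask how much more can. For zeros of Gaussian analytic functions the answer is known: the first intensity determines the whole law. This is the Calabi rigidity theorem of Sodin (\cite{Sodin}, \cite[Theorem 2.5.2]{HKPV}). There the intensity is $\frac1{4\pi}\Delta\log K(z,z)$, and $K$ is recovered by solving a Poisson equation and polarizing. In the determinantal case both factors in \eqref{eq:sigma} are unknown, and $K$ depends on $\mu$ in a nonlinear and nonlocal way.

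Our main result, Theorem~\ref{main}, is the determinantal counterpart of Calabi rigidity, together with an existence statement. Under a mild upper bound on $\sigma$, equation \eqref{eq:sigma} has a solution, unique up to multiplication by a zero-free entire function. Theorem~\ref{thm:limits} adds that the solution depends continuously on $\sigma$. This is a universality principle for \eqref{eq:gas} in which nothing is assumed about the weights: the local limit of the one-point function decides the local limit of the process.

For finitely many points the inverse problem is classical and is solved by convexity. See \cite{CCL} for particle systems, and \cite{BLY,Don}, where the solutions are called balanced embeddings or $\nu$-balanced metrics. In infinite dimension the convex functional diverges, and the results we know of in the plane assume rotational symmetry. Miles and Williamson \cite{MW} proved that $e^{z\bar w}$ is, up to a constant factor, the only radial solution for $\sigma=m/\pi$, where $m$ is the area measure. For $\sigma=m/\pi+t\delta_0$, $0<t<1$, a radial solution was constructed by J.~Sun and S.~Sun \cite{SS}, and J.~Sun \cite{Sun} proved that it is unique among radial ones.

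The closest predecessor of Theorem~\ref{thm:limits} is due to Lubinsky \cite{Lub}. For a fixed compactly supported measure on the line, with positive continuous density near a point, he showed that the sine kernel limit is equivalent to the asymptotic constancy of the rescaled diagonal $K(x,x)$. Necessary and sufficient conditions in terms of a fixed measure on the line are given in \cite{ELW}. In the plane, universality has been studied for smooth or real-analytic potentials; see e.g.\ \cite{AKM,HW,Ameur}. In all these works the local form of the weight is part of the hypothesis, whereas here it is part of the conclusion. A characterization of a different kind, of the $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ processes by the full hierarchy of loop equations, was obtained for rational $\beta$ in \cite{BH}.

To prove uniqueness we intersect two spaces with the same intensity $\sigma$. Once they are suitably normalized, a general estimate for reproducing kernels shows that the intersection has intensity $\sigma-\tau$, with $\tau$ a finite positive measure. The central step (Proposition~\ref{prop:main}) expresses the Cauchy transform of $\tau$ through a Hilbert--Schmidt operator, and deduces from its behavior at infinity that $\tau=0$.

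The paper is organized as follows. Section~\ref{sec:results} contains the definitions and the statements. Uniqueness is proved in Section~\ref{sec:unique}. Section~\ref{sec:limits} deals with existence, continuity and the corollaries.

We write $A\lesssim B$ when $A\leq CB$ with $C$ independent of the variables at hand, and $A\simeq B$ when also $B\lesssim A$. We put $\jap z=2+|z|$ and $\partial=\partial/\partial z$. Vague convergence is convergence against continuous functions of compact support.

\section{Division spaces and their determinantal processes. Results.}\label{sec:results}

Let $\mu$ be a locally finite positive measure on $\C$ and let $H\neq\{0\}$ be a reproducing kernel Hilbert space of entire functions. We call $(H,\mu)$ a \textit{division space} if:
\begin{itemize}
\item[(D1)] $\int|f|^2d\mu\leq\|f\|^2$ for all $f\in H$;
\item[(D2)] if $f\in H$ and $f(a)=0$, then $g=f/(z-a)$ belongs to $H$ and $\|g\|^2=\int|g|^2d\mu$.
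\end{itemize}
Fock spaces, polynomials of degree less than $N$ in $L^2(\mu)$ and the Paley--Wiener space of an interval are examples, all with equality in (D1). We allow an inequality because in a limit of such spaces some mass may escape to infinity. The division property goes back to de Branges \cite{dB}; for its role in determinantal processes see \cite{BR}.

Let $K$ be the reproducing kernel of $H$, and abbreviate $K(z)=K(z,z)$. By (D2) the functions of $H$ have no common zero, so $K(z)>0$. The integral operator with kernel $K$ on $L^2(\mu)$ is $JJ^*$, where $J:H\to L^2(\mu)$ is the natural map. It is a locally trace class positive contraction, so by the Macch\`i--Soshnikov theorem \cite[Theorem 3]{Sos} it defines a determinantal process. We call $\sigma=K(z)\mu$ the first intensity of $(H,\mu)$.

If $h$ is entire, the space $e^hH$, with the norm that makes $f\mapsto e^hf$ unitary and the measure $|e^{-h}|^2\mu$, is again a division space. We say that it is \textit{equivalent} to $(H,\mu)$. Equivalent spaces define the same process.

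A positive measure $\sigma$ on $\C$ will be called \textit{tame} if $\sigma(\C)=\infty$ and there exist $\theta<1$ and $M>0$ such that
\begin{equation}\label{eq:tame}
 \sigma\bigl(D(z,\jap z^{-M})\bigr)\leq\theta,\qquad z\in\C.
\end{equation}
Condition \eqref{eq:tame} holds as soon as $\sigma(D(z,r))\lesssim\jap z^{L}r^{\alpha}$ for $r\leq1$ and some $L,\alpha>0$. It thus admits polynomially bounded densities with arbitrary support, doubling measures, and Ahlfors regular measures of any positive dimension. It also admits atoms.

Here is the main result.

\begin{theorem}\label{main}
Every tame measure $\sigma$ is the first intensity of a division space, and this space is unique up to equivalence.
\end{theorem}

We fix one such space $(H_\sigma,\mu_\sigma)$, with kernel $K_\sigma$, and denote its process by $\Lambda_\sigma$.

\begin{theorem}\label{thm:limits}
Let $\sigma$ be tame. Let $(H_n,\mu_n)$ be arbitrary division spaces, with kernels $K_n$, first intensities $\sigma_n$ and processes $\Lambda_n$. The following are equivalent:
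\begin{itemize}
\item[(a)] $\sigma_n\to\sigma$ vaguely;
\item[(b)] $\Lambda_n\to\Lambda_\sigma$ in law;
\item[(c)] after replacing each $(H_n,\mu_n)$ by an equivalent space, $K_n\to K_\sigma$ locally uniformly in $\C^2$ and $\mu_n\to\mu_\sigma$ vaguely.
\end{itemize}
\end{theorem}

Polynomial ensembles are preserved by the maps $z\mapsto\lambda(z-z_0)$, so the theorem applies to \eqref{eq:gas} at any point and at any scale. In particular, every limit of such ensembles with a tame first intensity is one of the processes $\Lambda_\sigma$. This includes the edge process of the Ginibre ensemble and the weakly non-Hermitian bulk processes. Conversely, the proof shows that every $\Lambda_\sigma$ is a limit of polynomial ensembles.

\begin{remark}
Uniqueness fails without (D2). For every bounded set $B\subset\mathbb R$ of length $2\pi$, the functions in $L^2(\mathbb R)$ with spectrum in $B$ form a Hilbert space of entire functions whose first intensity is $dx$. Some upper bound on $\sigma$ is also necessary, since the first intensity of a simple process has no atom of mass greater than $1$. We do not know whether the polynomial rate in \eqref{eq:tame} can be dispensed with.
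\end{remark}

For Fock spaces we obtain the following. As in \cite{LM}, given a subharmonic $\phi$ with doubling Laplacian, $\rho(z)$ is the radius for which $\Delta\phi(D(z,\rho(z)))=1$, and $\Lambda_\phi$ is the process of the entire functions in $L^2(e^{-2\phi}\rho^{-2}dm)$.

\begin{corollary}\label{cor:Fock}
Let $\omega_1,\omega_2$ be weights on $\C$, locally bounded above and below, whose Fock spaces are infinite dimensional and have kernels $K_1,K_2$. Assume that $K_1(z)\omega_1(z)=K_2(z)\omega_2(z)$ a.e., and that this function is polynomially bounded. Then $\omega_2=|e^{-h}|^2\omega_1$ a.e., for some entire $h$.

Likewise, for every doubling subharmonic $\phi$, the process $\Lambda_\phi$ is the only process of a division space with its first intensity.
\end{corollary}

Next, let $\nu$ be a probability measure on $\C$ without atoms. For every $N$ there is an ensemble \eqref{eq:gas} whose first intensity is exactly $N\nu$ (see Lemma~\ref{lem:balanced}). Denote it by $\Lambda_N$ and its kernel by $K_N$. Then
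\[
 g_N=\frac1{4\pi N}\,\Delta\log K_N(z)
\]
is the density of the normalized $\nu$-balanced metric on the Riemann sphere. Donaldson \cite{Don} conjectured that these metrics converge. This is known for smooth positive volume forms \cite{Kel} and, in the weak topology, for measures of finite energy \cite{BBGZ}; both results hold in any dimension. On the sphere we get strong convergence with no regularity at all.

\begin{corollary}\label{cor:balanced}
Let $d\nu=g\,dm$ be a probability measure. At every Lebesgue point $z_0$ of $g$ with $g(z_0)>0$, the processes $\sqrt{\pi Ng(z_0)}\,(\Lambda_N-z_0)$ converge in law to the infinite Ginibre process, and $g_N(z_0)\to g(z_0)$. Moreover, $g_N\to g$ in $L^1(\C)$.
\end{corollary}

Theorem~\ref{thm:limits} identifies the local limits of $\Lambda_N$ at other points too. For instance, let $\nu$ be uniform on a bounded $\mathcal C^1$ domain. At a boundary point the limit is $\Lambda_\sigma$, with $\sigma$ the restriction of $m/\pi$ to a half-plane, whatever the domain.

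\section{Rigidity: proof of the uniqueness in Theorem~\ref{main}}\label{sec:unique}

\subsection{Preliminaries}
Let $(H,\mu)$ be any division space, with first intensity $\sigma$. Write
\[
 K_a=K(\cdot,a),\qquad k_a=K_a/\sqrt{K(a)},\qquad Z_a=\{f\in H: f(a)=0\}.
\]
For a finite dimensional $V\subset H$ with orthonormal basis $\{f_i\}$, let $\sigma_V=\sum|f_i|^2\mu$. Then $\sigma_V\leq\sigma$ and $\sigma_V(\C)\leq\dim V$. In particular, the Berezin measure $B_a=|k_a|^2\mu$ satisfies $B_a\leq\sigma$ and $B_a(\C)\leq1$.

The \textit{defect} of $H$ is the operator $0\leq E\leq1$ given by
\[
 \langle Ef,g\rangle=\langle f,g\rangle-\int f\bar g\,d\mu .
\]
The norm identity in (D2) says that $E(f/(z-a))=0$ for $f\in Z_a$.

Singular integrals will be controlled by
\[
 I(a)=\int_{D(a,1)}\frac{d\sigma(w)}{|w-a|},\qquad\text{for which}\quad \int_{D(0,R)}I\,dm\leq2\pi\,\sigma(D(0,R+1)).
\]
We shall also use that, for $|w|\neq t$,
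\begin{equation}\label{eq:mean}
 \text{the mean of $\ \frac a{w-a}\ $ over $|a|=t$ is $-1$ if $|w|<t$, and $0$ otherwise.}
\end{equation}

The solutions of $\Delta U=2\pi\sigma$ differ by harmonic functions. Our first lemma shows that the space singles out one of them.

\begin{lemma}\label{lem:potential}
There is a subharmonic function $U$ with $\Delta U=2\pi\sigma$, unique up to an additive constant, such that for a.e.\ $a\in\C$ and all $f\in H$
\begin{equation}\label{eq:Ward}
 f'(a)-2\,\partial U(a)f(a)=\int\frac{f(w)\overline{K_a(w)}}{w-a}\,d\mu(w).
\end{equation}
Passing from $H$ to $e^hH$ replaces $U$ by $U+\operatorname{Re}h$.
\end{lemma}

\begin{proof}
Let $I(a)<\infty$, so that the integral converges absolutely. If $f(a)=0$ and $g=f/(z-a)$, then $Eg=0$ and the integral equals $g(a)=f'(a)$. Hence $f'(a)$ minus the integral is a linear functional vanishing on $Z_a$, and it has the form $G(a)f(a)$.

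Let $D$ be a disk on which some $f\in H$ has no zeros. For $a\in D$, the integral equals
\[
 f(a)\int_D\frac{d\sigma(w)}{w-a}+\int_D\frac{K(a,w)f(w)-K(w)f(a)}{w-a}\,d\mu(w)
 +\int_{\C\setminus D}\frac{K(a,w)f(w)}{w-a}\,d\mu(w),
\]
and the last two terms are holomorphic in $a\in D$. So $G(a)-\int_D\frac{d\sigma(w)}{a-w}$ is holomorphic in $D$, and $\bar\partial G=\pi\sigma$. Given any $U_0$ with $\Delta U_0=2\pi\sigma$, we thus have $G-2\partial U_0=h'$ with $h$ entire, and we take $U=U_0+\operatorname{Re}h$. The remaining assertions are read from \eqref{eq:Ward}.
\end{proof}

We call $U$ the \textit{potential} of $H$, and we set $W(z)=\log K(z)-2U(z)$. Taking $f=K_a$ in \eqref{eq:Ward} gives
\begin{equation}\label{eq:dW}
 \partial W(a)=\int\frac{dB_a(w)}{w-a}.
\end{equation}
For smooth weights, the $\bar\partial$ derivative of this identity is Ward's equation, as used in \cite{AKM}.

\begin{lemma}\label{lem:Jensen}
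For a.e.\ $(a,b)\in\C^2$,
\[
 W(a)-W(b)\leq\int\log\frac{|w-b|^2}{|w-a|^2}\,dB_a(w).
\]
\end{lemma}

For polynomials, $K(b)/K(a)$ is the expectation of a product over $N-1$ particles and this is Jensen's inequality. We reach the general case through the quasitriangularity of compact operators \cite{Hal1}.

\begin{proof}
By Fubini's theorem, for a.e.\ $(a,b)$ the function $I$ is finite at $a$ and $b$ and integrable on the segment $[a,b]$, and \eqref{eq:dW} holds a.e.\ on this segment. Fix such a pair. The logarithmic potentials below are then absolutely continuous along $[a,b]$ and can be differentiated under the integral sign.

Define $Af=(f-\langle f,k_a\rangle k_a)/(z-a)$. This operator is bounded on $H$ by the closed graph theorem. It is also compact. Indeed, if $f_n\to0$ weakly then $Af_n\to0$ locally uniformly, while $\|Af_n\|^2=\int|Af_n|^2d\mu$ and the part of this integral over $|w-a|>R$ is at most $\|f_n\|^2/R^2$.

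Given a finite dimensional $X_0\ni k_a$, put $X_{l+1}=X_l+AX_l$ and let $Q_l$ be the projection onto $X_l$. The operator $(1-Q_l)AQ_l=(Q_{l+1}-Q_l)AQ_l$ has rank at most $\dim X_0$. Its norm tends to $0$, since $A$ is compact and $Q_{l+1}-Q_l\to0$ strongly. Letting $X_0$ increase, we find finite dimensional spaces $V_n\ni k_a$ whose projections satisfy
\begin{equation}\label{eq:quasi}
 P_n\to1\ \text{strongly},\qquad \|(1-P_n)AP_n\|_{\mathrm{tr}}\to0,
\end{equation}
where $\|\cdot\|_{\mathrm{tr}}$ is the trace norm.

For $c\in[a,b]$ and $f\in Z_a$ let
\[
 T_cf=\frac{z-c}{z-a}\,f=f+(a-c)Af.
\]
By (D2), $T_c$ is an isomorphism from $Z_a$ onto $Z_c$, and by continuity $\|T_c^{-1}\|$ is bounded on the segment. Take an orthonormal basis $\{f_i\}$ of $Y_n=V_n\cap Z_a$ and set
\[
 \Theta_n(c)=\log\det\bigl(\langle T_cf_i,T_cf_j\rangle\bigr)-\int\log\frac{|w-c|^2}{|w-a|^2}\,d\sigma_{Y_n}(w).
\]
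Clearly $\Theta_n(a)=0$. We may choose the basis so that the $T_bf_i$ are orthogonal. Since $ET_bf_i=Ef_i$,
\[
 \|T_bf_i\|^2=\int\frac{|w-b|^2}{|w-a|^2}\,|f_i|^2d\mu+\Bigl(1-\int|f_i|^2d\mu\Bigr),
\]
and Jensen's inequality gives $\Theta_n(b)\geq0$.

As $\partial_cT_cf=-Af=T_cf/(c-z)$ and $EA=0$, differentiation of the determinant yields
\[
 \partial\Theta_n(c)=\int\frac{d(\sigma_{T_cY_n}-\sigma_{Y_n})(w)}{c-w}.
\]
Let $\Theta(c)=W(c)-W(a)+\int\log\frac{|w-c|^2}{|w-a|^2}\,dB_a(w)$. By \eqref{eq:dW},
\[
 \partial(\Theta_n-\Theta)(c)=\int\frac{d\lambda_{n,c}(w)}{c-w},\qquad
 d\lambda_{n,c}(w)=\langle(P_{n,c}-P_n)K_w,K_w\rangle\,d\mu(w),
\]
where $P_{n,c}$ is the projection onto $T_cY_n\oplus\C k_c$. The projections $P_{n,c}$ and $P_n$ have the same finite rank, so $(1-P_n)P_{n,c}$ and $(1-P_{n,c})P_n$ have the same singular values. Therefore
\[
 \|P_{n,c}-P_n\|_{\mathrm{tr}}\leq2\|(1-P_n)P_{n,c}\|_{\mathrm{tr}}\lesssim\|(1-P_n)k_c\|+\|(1-P_n)AP_n\|_{\mathrm{tr}} .
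\]
By \eqref{eq:quasi}, the left side is at most some $\varepsilon_n\to0$, uniformly in $c\in[a,b]$. Hence $|\lambda_{n,c}|\leq\varepsilon_n\sigma$ and $|\lambda_{n,c}|(\C)\leq\varepsilon_n$, so that $|\partial(\Theta_n-\Theta)(c)|\leq\varepsilon_n(1+I(c))$. Integrating along the segment we get $\Theta(b)=\lim\Theta_n(b)\geq0$.
\end{proof}

We deduce a two-sided estimate of the kernel in terms of the potential. Say that $(z,r)$ is \textit{light} if $0<r\leq1/2$ and $\sigma(D(z,2r))\leq1-r$. Let $U_r(z)$ be the mean of $U$ on $D(z,r^2)$.

\begin{lemma}\label{lem:growth}
There is an absolute constant $C$ such that, if $(z_1,r_1)$ and $(z_2,r_2)$ are light,
\[
 \Bigl|\log\frac{K(z_1)}{K(z_2)}-2U_{r_1}(z_1)+2U_{r_2}(z_2)\Bigr|\leq C\log\frac{2+|z_1-z_2|}{r_1r_2}.
\]
\end{lemma}

\begin{proof}
Let $(z,r)$ be light, $a\in D(z,r)$, $f\in Z_a$ and $g=f/(w-a)$. Splitting the integral at $|w-a|=r$,
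\[
 \|g\|^2=\int|g|^2d\mu\leq(1-r)\|g\|^2+r^{-2}\|f\|^2 .
\]
Thus $|f'(a)|^2=|g(a)|^2\leq r^{-3}K(a)\|f\|^2$, and by the extremal formula for the Bergman metric
\[
 0\leq\partial\bar\partial\log K(a)=\frac{\sup\{|f'(a)|^2: f\in Z_a,\ \|f\|\leq1\}}{K(a)}\leq r^{-3}.
\]
Consequently $\log K(z)$ differs by at most $1$ from its mean on $D(z,r^2)$.

It remains to compare the means of $W$ on the disks $D(z_i,s_i)$, $s_i=r_i^2$. Lemma~\ref{lem:Jensen} gives
\[
 W(a)-W(b)\leq2\log\Bigl(1+\frac{|a-b|}{s_1}\Bigr)+2\int\log^+\frac{s_1}{|w-a|}\,d\sigma(w).
\]
The mean of the last term over $a\in D(z_1,s_1)$ is at most $\sigma(D(z_1,2s_1))\leq1$. Average also over $b\in D(z_2,s_2)$, and then exchange the two points.
\end{proof}

For the rest of the section $\sigma$ is a fixed tame measure. By \eqref{eq:tame} there is an integer $q$ such that
\[
 \sigma(D(0,R))\lesssim R^q,\qquad R\geq1 .
\]
Also, $(z,r(z))$ is light for all $z$ if $r(z)=\jap z^{-M'}$ with $M'$ large. Denote by $u^*(z)$ the mean of a function $u$ on $D(z,r(z)^2)$. By Lemma~\ref{lem:growth}, every division space with first intensity at most $\sigma$ satisfies
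\begin{equation}\label{eq:growth}
 \log K(z)=2U^*(z)+O(\log\jap z),\qquad z\in\C.
\end{equation}
We write $\Omega_R=\{R<|a|<2R\}$; means over $\Omega_R$ are taken with respect to area.

\begin{lemma}\label{lem:member}
Let $(H,\mu)$ have first intensity $\sigma$ and let $F$ be entire.
\begin{itemize}
\item[(a)] If $|F(z)|\lesssim\jap z^{-q-2}\sqrt{K(z)}$, then $F\in H$ and $EF=0$.
\item[(b)] If $|F(z)|\lesssim\jap z^{L}\sqrt{K(z)}$ for some $L\in\mathbb N$, and $F=0$ on $\supp\sigma$, then $F\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Note that $F\in L^2(\mu)$. Fix $b\in\C$, and for entire $g\in L^2(\mu)$ put $\ell(g)=g(b)-\int g\overline{K_b}\,d\mu$. Define
\[
 \Phi(a)=\ell\Bigl(\frac{F-F(a)f}{z-a}\Bigr),\qquad\text{where $f\in H$, $f(a)=1$.}
\]
By (D2) this does not depend on $f$. Locally we may take $f=f_0/f_0(a)$ with $f_0$ fixed, so $\Phi$ is entire. Taking instead $f=K_a/K(a)$, we have $|F(a)f|\lesssim\jap a^{-q-2}|k_a|$. Hence, for large $|a|$,
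\[
 a\Phi(a)=\frac{aF(b)}{b-a}-\int\frac a{w-a}\,F\overline{K_b}\,d\mu+O\bigl(|a|^{-q-1}(1+I(a))\bigr).
\]
Take means over $\Omega_R$ and let $R\to\infty$. The left side has mean $0$ and the mean of the error tends to $0$, so \eqref{eq:mean} gives $\ell(F)=0$. Since $b$ is arbitrary, $F=J^*F$. Thus $F\in H$ and $\|F\|^2\leq\int|F|^2d\mu$.

(b) If $F\not\equiv0$, then $\supp\sigma$ is an infinite discrete set. Let $Q$ be a polynomial of degree $d=L+q+2$ with simple zeros in this set, and let $x_1,\dots,x_l$ be further points of it. By (a), the functions $F/((z-x_i)Q)$ span an $l$-dimensional subspace $V\subset\ker E$. The measure $\sigma_V$ is carried by $d+l$ points, so $l=\sigma_V(\C)\leq\theta(d+l)$. This is false for large $l$.
\end{proof}

Put
\[
 \varphi_a(w)=\frac w{w-a}=1+\frac a{w-a}.
\]
For a finite positive measure $\nu\lesssim\sigma$ and $|a|\geq1$ define
\[
 \M_\nu(a)=\Bigl(\int_{|w-a|\geq|a|^{-q}}|\varphi_a|^2\,d\nu\Bigr)^{1/2}+\int_{|w-a|<|a|^{-q}}|\varphi_a|\,d\sigma .
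\]
Suppose that a measure $\lambda$ and functions $x,y$ satisfy $|x|^2\lambda\leq\sigma$, $\int|x|^2d\lambda\leq1$ and $|y|^2\lambda\leq\nu$. Then, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
 \int|\varphi_a\,x\,y|\,d\lambda\lesssim\M_\nu(a),
\end{equation}
with a constant depending only on $\nu$ and $\sigma$.

\begin{lemma}\label{lem:average}
There is a sequence $R_l\to\infty$ such that the mean of $\M_\nu$ over $\Omega_{R_l}$ tends to $0$.
\end{lemma}

\begin{proof}
By Fubini's theorem, the mean over $\Omega_R$ of the second term is $\lesssim R^{-1-q}\sigma(D(0,3R))\lesssim1/R$. The mean of the square of the first one is
\[
 \lesssim(\log R)\,\nu\{R/2\leq|w|\leq4R\}+\int\min\bigl(1,|w|^2/R^2\bigr)\,d\nu(w).
\]
The last integral tends to $0$. The numbers $c_k=\nu\{2^{k-1}\leq|w|\leq2^{k+2}\}$ are summable, hence $\liminf kc_k=0$, and we take $R_l$ among the powers of $2$.
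\end{proof}

The last preliminary lemma describes the defect. It is not needed when equality holds in (D1).

\begin{lemma}\label{lem:defect}
Let $(H,\mu)$ have first intensity at most $\sigma$, and assume that no nonzero element of $H$ vanishes $\mu$-a.e. Then $E$ has rank at most one. If $Ef\neq0$, there is a finite measure $\nu\lesssim\sigma$ such that, for $a$ outside a null set,
\[
 a\Bigl(\frac{f'(a)}{f(a)}-2\,\partial U(a)\Bigr)\longrightarrow\|E\|-1\qquad\text{as }\M_\nu(a)\to0 .
\]
\end{lemma}

\begin{proof}
For $g\in Z_a$ we have $\varphi_ag\in H$ and $E(\varphi_ag)=Eg$. Therefore, for $h\in H$,
\[
 \langle g,Eh\rangle=\langle\varphi_ag,Eh\rangle=\int\varphi_a\,g\,\overline{Eh}\,d\mu+\langle g,E^2h\rangle .
\]
Since $Z_a^\perp=\C k_a$, estimate \eqref{eq:CS} gives
\begin{equation}\label{eq:line}
 \operatorname{dist}\bigl((E-E^2)h,\C k_a\bigr)\lesssim\M_\nu(a)\qquad\text{if }\nu\geq|Eh|^2\mu .
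\end{equation}
By Lemma~\ref{lem:average}, any two vectors in the range of $E-E^2$ are arbitrarily close to a common line, so they are proportional. By hypothesis $1-E$ is injective. Hence either $E=0$, or $E=d\langle\cdot,e\rangle e$ with $\|e\|=1$ and $0<d<1$.

Let $Ef\neq0$ and $\nu=(|e|^2+|f|^2)\mu$. As $\M_\nu(a)\to0$, \eqref{eq:line} shows that $k_a$ is within $o(1)$ of a unimodular multiple of $e$. In particular $|\langle f,k_a\rangle|\to|\langle f,e\rangle|>0$. Multiplying \eqref{eq:Ward} by $a/f(a)$ we obtain
\[
 a\Bigl(\frac{f'(a)}{f(a)}-2\,\partial U(a)\Bigr)=\frac{\int\varphi_af\,\overline{k_a}\,d\mu}{\langle f,k_a\rangle}-1+\frac{d\,\langle f,e\rangle\langle e,k_a\rangle}{\langle f,k_a\rangle}.
\]
The first term on the right tends to $0$ by \eqref{eq:CS}, and the last one tends to $d$.
\end{proof}

\subsection{Proof of uniqueness. Main Proposition}
Let $(H_1,\mu_1)$ and $(H_2,\mu_2)$ be division spaces with the same tame first intensity $\sigma$. Their kernels and defects carry the corresponding index. The two potentials differ by a harmonic function. By Lemma~\ref{lem:potential}, after replacing $H_2$ by an equivalent space we may assume that \textit{both spaces have the same potential $U$}. Then \eqref{eq:growth} provides an integer $L$ such that
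\begin{equation}\label{eq:compare}
 \jap z^{-2L}\lesssim K_1(z)/K_2(z)\lesssim\jap z^{2L}.
\end{equation}

Consider
\[
 H_\cap=H_1\cap H_2,\qquad\|f\|_\cap^2=\|f\|_1^2+\|f\|_2^2,\qquad\mu_\cap=\mu_1+\mu_2=\Bigl(\frac1{K_1}+\frac1{K_2}\Bigr)\sigma .
\]
This pair satisfies (D1) and (D2). Moreover,
\begin{equation}\label{eq:two}
 |f(z)|^2\Bigl(\frac1{K_1(z)}+\frac1{K_2(z)}\Bigr)\leq\|f\|_1^2+\|f\|_2^2,\qquad f\in H_\cap ,
\end{equation}
so $\sigma_\cap=K_\cap\mu_\cap\leq\sigma$. Let $\tau=\sigma-\sigma_\cap$.

\begin{lemma}\label{lem:finite}
The space $H_\cap$ is not trivial, and $\tau(\C)<\infty$.
\end{lemma}

\begin{proof}
Let $N=L+q+2$, and let $H'$ consist of the entire functions $F$ with $z^NF\in H_1$. Give it the norm $\|z^NF\|_1$ and the measure $|z|^{2N}\mu_1$. Since $\sigma(\C)=\infty$, the space $H_1$ is infinite dimensional, so $H'\neq\{0\}$. It is a division space with first intensity $\sigma-\sigma_V$, where $V=H_1\ominus z^NH'$ has dimension at most $N$. Its potential $U'$ therefore satisfies
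\[
 U(z)-U'(z)=v(z)+\int\log\frac{|z-w|}{1+|w|}\,d\sigma_V(w)\leq v(z)+N\log\jap z
\]
almost everywhere, with $v$ harmonic in $\C$.

We have $H'\subset H_1$ by (D2), and $H'\subset H_2$ by \eqref{eq:compare} and Lemma~\ref{lem:member}(a). So $H_\cap$ is a division space containing $H'$. The inclusion is bounded, by the closed graph theorem, hence the kernel of $H'$ is $\lesssim K_\cap$ on the diagonal. Applying \eqref{eq:growth} to both spaces we get $(U'-U_\cap)^*\leq C\log\jap z$.

Now $U-U_\cap$ agrees a.e.\ with a subharmonic function $u$ with $\Delta u=2\pi\tau$, and
\[
 u\leq u^*=(U-U')^*+(U'-U_\cap)^*\leq v+C'\log\jap z .
\]
By Jensen's formula $\tau(\C)\leq C'$.
\end{proof}

The heart of the proof is the following statement.

\begin{proposition}\label{prop:main}
$\tau=0$.
\end{proposition}

\begin{proof}
For $|a|\geq1$ let
\[
 \Gamma(a)=2a\,\partial(U_\cap-U)(a).
\]
Since $\tau$ is finite, $\Gamma(a)=\int\frac a{w-a}\,d\tau(w)+ah(a)$ with $h$ entire. By \eqref{eq:mean},
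\begin{equation}\label{eq:charge}
 \text{the mean of $\Gamma$ over $\Omega_R$ tends to $-\tau(\C)$ as $R\to\infty$.}
\end{equation}
We shall estimate $\Gamma$ in a second way, using the geometry of a pair of projections (cf.\ \cite{Hal2}).

\medskip
\textit{Step 1. Two projections.} By Lemmas~\ref{lem:member}(b) and \ref{lem:defect}, the defects $E_1$, $E_2$, $E_\cap$ have rank at most one. Let
\[
 \mathcal L=L^2(\mu_1)\oplus L^2(\mu_2)\oplus\mathcal N,\qquad\mathcal N=\operatorname{ran}E_1\oplus\operatorname{ran}E_2 ,
\]
and write its elements as $x=(x_1,x_2,x_\infty)$. We embed $\mathcal H=H_1\oplus H_2$ isometrically in $\mathcal L$ by
\[
 (f_1,f_2)\longmapsto\bigl(f_1,f_2,E_1^{1/2}f_1\oplus E_2^{1/2}f_2\bigr),
\]
and $H_\cap$ in $\mathcal H$ by $f\mapsto(f,f)$. Let $\mathcal R=\mathcal H\ominus H_\cap$ and let $P$ be the projection of $\mathcal L$ onto $\mathcal H$.

Put $t_1=K_2/(K_1+K_2)$ and $t_2=K_1/(K_1+K_2)$, so that $\mu_j=t_j\mu_\cap$. Then
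\[
 px=(\tilde x,\tilde x,x_\infty),\qquad\tilde x=t_1x_1+t_2x_2,
\]
defines an orthogonal projection of $\mathcal L$ which fixes $H_\cap$. Hence $Pp$ maps $\mathcal R$ into itself. Call this restriction $S$; it satisfies $0\leq S\leq1$.

Let $\{\xi^l\}$ be an orthonormal basis of $\mathcal R$. The functional $x\mapsto\tilde x(w)$ has squared norm $t_1^2K_1+t_2^2K_2$ on $\mathcal H$, and $K_\cap$ on $H_\cap$. Therefore
\[
 \sum_l|\tilde\xi^l|^2\,\mu_\cap=\Bigl(\frac{K_1K_2}{K_1+K_2}-K_\cap\Bigr)\mu_\cap=\tau ,
\]
and
\[
 \operatorname{trace}S=\sum_l\|p\xi^l\|^2\leq\tau(\C)+\dim\mathcal N<\infty .
\]
If $S\xi=\xi$, then $p\xi=\xi$, so the entire function $\xi_1-\xi_2$ vanishes on $\supp\sigma$. By \eqref{eq:compare} and Lemma~\ref{lem:member}(b) it vanishes identically. Then $\xi\in H_\cap\cap\mathcal R=\{0\}$. As $S$ is compact, it follows that $\|S\|<1$. We can thus define the Hilbert--Schmidt operator
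\[
 Y=(1-P)\,p\,(1-S)^{-1}=(p-S)(1-S)^{-1}:\mathcal R\longrightarrow\mathcal L\ominus\mathcal H .
\]
Since $p$ does not change the last component, $(Y\xi)_\infty=\xi_\infty$. The components $(Y\xi)_j$, $j=1,2$, are continuous functions with $|(Y\xi)_j|\lesssim\|\xi\|\sqrt{K_j}$. Consequently the measure $\nu=\sum_{j,l}|(Y\xi^l)_j|^2\mu_j$ is finite, $\nu\lesssim\sigma$, and
\begin{equation}\label{eq:nu}
 |(Y\xi)_j|^2\mu_j\leq\|\xi\|^2\,\nu,\qquad\xi\in\mathcal R,\quad j=1,2.
\end{equation}

\medskip
\textit{Step 2. A formula for $\Gamma$.} Fix $a$ such that $I(a)<\infty$ and \eqref{eq:Ward} holds for $H_1$, $H_2$ and $H_\cap$. For $x,y\in\mathcal L$ with continuous components the integrals
\[
 [x,y]=\sum_{j=1}^2\int\frac{x_j\overline{y_j}}{w-a}\,d\mu_j(w)
\]
converge absolutely. This form has two properties:
\begin{itemize}
\item[(i)] $[px,y]=[x,py]$;
\item[(ii)] $[x,y]=0$ if $y\perp\mathcal H$, $x\in\mathcal H$ and $x_1(a)=x_2(a)=0$.
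\end{itemize}
The first holds because $p$ acts pointwise. For the second, (D2) says that $x'=(x_1/(w-a),x_2/(w-a),0)$ lies in $\mathcal H$, and $[x,y]=\langle x',y\rangle$.

Let $\kappa=(K_{1,a},0)\in\mathcal H$ if $K_1(a)\leq K_2(a)$, and $\kappa=(0,K_{2,a})$ otherwise. In both cases the projection of $\kappa$ onto $H_\cap$ is $K_{\cap,a}$. Thus
\begin{equation}\label{eq:xi}
 \xi:=\kappa-K_{\cap,a}\in\mathcal R,\qquad\|\xi\|^2\leq\min\bigl(K_1(a),K_2(a)\bigr).
\end{equation}
Take $f\in H_\cap$ with $f(a)=1$. By \eqref{eq:Ward},
\[
 [f,\kappa]=f'(a)-2\,\partial U(a),\qquad[f,K_{\cap,a}]=f'(a)-2\,\partial U_\cap(a),
\]
and so $\Gamma(a)=a[f,\xi]$. It is the equality of the two potentials that has allowed us to choose the smaller kernel in \eqref{eq:xi}.

Let $\eta=(1-S)^{-1}\xi$ and $x=\bigl(K_{1,a}/K_1(a),K_{2,a}/K_2(a)\bigr)\in\mathcal H$. Using (i) with $pf=f$, and then (ii) for $f-x$, we find
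\[
 [f,\xi]=[f,\eta-S\eta]=[f,p\eta-S\eta]=[f,Y\xi]=[x,Y\xi].
\]
Since $a/(w-a)=\varphi_a(w)-1$ and $\langle x,Y\xi\rangle=0$, this gives
\[
 \Gamma(a)=\sum_{j=1}^2\int\varphi_a\,x_j\,\overline{(Y\xi)_j}\,d\mu_j+\langle x_\infty,\xi_\infty\rangle .
\]
By \eqref{eq:xi} we have $\|\xi\|\,|x_j|\leq|k_{j,a}|$ for both values of $j$, and $\|\xi\|\,\|x\|\leq\sqrt2$. Hence \eqref{eq:CS} and \eqref{eq:nu} yield
\begin{equation}\label{eq:key}
 \bigl|\Gamma(a)-\langle x_\infty,\xi_\infty\rangle\bigr|\lesssim\M_\nu(a),\qquad|\Gamma(a)|\lesssim1+\M_\nu(a).
\end{equation}

\medskip
\textit{Step 3. The sign of $\Gamma$.} We claim that, after enlarging $\nu$ if necessary, for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{eq:sign}
 \operatorname{Re}\Gamma(a)\geq-\varepsilon-C_\varepsilon\,\M_\nu(a)\qquad\text{for a.e. }|a|\geq1 .
\end{equation}

If $E_\cap=0$, the elements of $H_\cap$ have no component in $\mathcal N$. Then $\xi_\infty=\kappa_\infty$, and $\langle x_\infty,\xi_\infty\rangle=\langle E_jk_{j,a},k_{j,a}\rangle_j\geq0$, where $j$ is the index used to define $\kappa$. The claim follows from \eqref{eq:key}.

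If $E_\cap\neq0$, take a unit vector $e\in H_\cap$ with $E_\cap e=\|E_\cap\|e$. Then
\[
 \|E_\cap\|=\langle E_1e,e\rangle_1+\langle E_2e,e\rangle_2,\qquad\|e\|_1^2+\|e\|_2^2=1 .
\]
Among the indices with $E_je\neq0$, choose one with the largest $\|E_j\|$; it satisfies $\|E_j\|\geq\|E_\cap\|$. Apply Lemma~\ref{lem:defect} to the function $e$ in $H_j$ and in $H_\cap$, add the two resulting measures to $\nu$, and subtract the two limits. We obtain
\[
 \Gamma(a)\longrightarrow\|E_j\|-\|E_\cap\|\geq0\qquad\text{as }\M_\nu(a)\to0 .
\]
Together with the second estimate in \eqref{eq:key}, this proves \eqref{eq:sign}.

Finally, average \eqref{eq:sign} over the annuli of Lemma~\ref{lem:average}. By \eqref{eq:charge} we get $\tau(\C)\leq\varepsilon$, for every $\varepsilon>0$.
\end{proof}

\subsection{Proof of uniqueness. Conclusion}
Let $\Sigma=\supp\sigma$. By Proposition~\ref{prop:main} and continuity, $K_\cap=K_1K_2/(K_1+K_2)$ on $\Sigma$. For $w\in\Sigma$ the function $f=K_{\cap,w}$ therefore gives equality in \eqref{eq:two} at $z=w$. So $f$ is a multiple of both $K_{1,w}$ and $K_{2,w}$, that is,
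\[
 K_1(z,w)=c(w)K_2(z,w),\qquad z\in\C,\ w\in\Sigma,
\]
where $c=K_1/K_2>0$. By Hermitian symmetry, $K_2(z,w)=0$ whenever $z,w\in\Sigma$ and $c(z)\neq c(w)$.

Suppose that $c(w_0)\neq c(w_1)$ for two points of $\Sigma$. Then $K_{2,w_0}\overline{K_{2,w_1}}$ vanishes on $\Sigma$, and $K_{2,w_0}$ has a zero of some order $k\geq1$ at $w_1$. The function $g=K_{2,w_0}/(z-w_1)^k$ satisfies $E_2g=0$ and $g(w_1)\neq0$. But
\[
 g(w_1)=\int g\,\overline{K_{2,w_1}}\,d\mu_2=g(w_1)\,\sigma(\{w_1\}),
\]
which contradicts \eqref{eq:tame}. Hence $c$ is constant on $\Sigma$.

For each $w\in\C$ the function $K_{1,w}-cK_{2,w}$ now vanishes on $\Sigma$. By \eqref{eq:compare} and Lemma~\ref{lem:member}(b) it vanishes identically. Thus $K_1=cK_2$ on $\C^2$ and $\mu_2=c\mu_1$, so the two spaces are equivalent. \qed

\section{Local limits: existence, and proof of Theorem~\ref{thm:limits} and the corollaries}\label{sec:limits}

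\subsection{Compactness}

\begin{proposition}\label{prop:compact}
Let $(H_n,\mu_n)$ be division spaces whose first intensities $\sigma_n$ converge vaguely to a tame measure $\sigma$. After passing to a subsequence and to equivalent spaces, $K_n\to K$ locally uniformly in $\C^2$ and $\mu_n\to\mu$ vaguely, where $K$ is the kernel of a division space $(H,\mu)$ with first intensity $\sigma$.
\end{proposition}

\begin{proof}
Fix $U$ with $\Delta U=2\pi\sigma$. Given $R$, let $\chi$ be continuous, compactly supported and equal to $1$ on $D(0,2R)$. The logarithmic potential of $\chi(\sigma_n-\sigma)$ tends to $0$ in $L^1_{\mathrm{loc}}$, and it differs from $U_n-U$ by a function harmonic in $D(0,2R)$. We approximate this function on $D(0,R)$ by harmonic polynomials and use a diagonal argument in $R$. By Lemma~\ref{lem:potential}, we may then pass to equivalent spaces for which $U_n\to U$ in $L^1_{\mathrm{loc}}$. Since potentials are defined up to a constant, we may also assume that $K_n(0)=1$.

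Given $R$, choose $0<r<1/2$ with $\sigma(D(z,3r))\leq1-2r$ for $|z|\leq R$. For large $n$, all the pairs $(z,r)$ with $|z|\leq R$ are light for $\sigma_n$. Lemma~\ref{lem:growth} then shows that $|\log K_n(z)|$ is bounded on compact sets, uniformly in $n$. By Montel's theorem, a subsequence of $K_n(z,w)$ converges locally uniformly to a positive semidefinite kernel $K$ with $K(z)>0$. Along it, $\mu_n=\sigma_n/K_n\to\mu:=\sigma/K$ vaguely.

Let $H$ be the space with reproducing kernel $K$. We use two facts.
\begin{itemize}
\item[(i)] Every $f\in H$ is a locally uniform limit of functions $f_n\in H_n$ with $\|f_n\|\to\|f\|$. This is clear for finite combinations of kernels, and follows in general by a diagonal argument.
\item[(ii)] If $g_n\in H_n$, $g_n\to g$ pointwise and $\|g_n\|\to s$, then $g\in H$ and $\|g\|\leq s$. Indeed, $s^2K(z,w)-g(z)\overline{g(w)}$ is a limit of positive semidefinite kernels.
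\end{itemize}
Property (D1) follows from (i) and the vague convergence of $\mu_n$. To check (D2), let $f(a)=0$ and take $f_n$ as in (i). The functions
\[
 g_n=\frac{f_n-\langle f_n,k_{n,a}\rangle k_{n,a}}{z-a}
\]
converge locally uniformly to $g=f/(z-a)$, and $\int_{|w-a|>R}|g_n|^2d\mu_n\leq\|f_n\|^2/R^2$. Hence
\[
 \|g_n\|^2=\int|g_n|^2d\mu_n\longrightarrow\int|g|^2d\mu .
\]
By (ii) and (D1), $g\in H$ and $\|g\|^2=\int|g|^2d\mu$.
\end{proof}

\subsection{Existence in Theorem~\ref{main}}
The finite dimensional case is the existence of balanced embeddings \cite{BLY,Don}. We recall the argument, in the generality that we need.

\begin{lemma}\label{lem:balanced}
Let $\sigma$ have total mass $N\in\mathbb N$, $N\geq1$, and no atom of mass $\geq1$. There is a measure $\mu$ such that the polynomials of degree less than $N$, with the norm of $L^2(\mu)$, have first intensity $\sigma$.
\end{lemma}

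\begin{proof}
Let $v(z)$ be the column vector $(1,z,\dots,z^{N-1})$. On the positive definite matrices $X$ of determinant $1$ consider
\[
 \Psi(X)=\int\log\frac{v^*Xv}{v^*v}\,d\sigma .
\]
We first show that $\Psi(X_n)\to+\infty$ if $\|X_n\|\to\infty$. Let $t_n\in\mathbb R^N$ list the logarithms of the eigenvalues of $X_n$ in decreasing order. Passing to a subsequence, $t_n/|t_n|\to s$ and the corresponding eigenvectors converge to an orthonormal basis $u_1,\dots,u_N$. Let $i(z)$ be the first index with $u_i^*v(z)\neq0$. Any $N$ of the vectors $v(z)$ are independent, so for $1\leq k<N$ the set $\{i(z)>k\}$ has at most $N-k$ points, and its mass is less than $N-k$. By Fatou's lemma,
\[
 \liminf_n\frac{\Psi(X_n)}{|t_n|}\geq\int s_{i(z)}\,d\sigma=Ns_1-\sum_{k=1}^{N-1}(s_k-s_{k+1})\,\sigma\{i(z)>k\}>\sum_{k=1}^Ns_k=0 .
\]

Thus $\Psi$ attains its minimum at some $X$. Setting $\mu=\sigma/(v^*Xv)$, the Lagrange condition reads $\int vv^*d\mu=cX^{-1}$. Multiplying by $X$ and taking traces gives $c=1$. So the entries of $X^{1/2}v$ are orthonormal in $L^2(\mu)$, and $K(z)=v^*Xv$.
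\end{proof}

Now let $\sigma$ be tame. For each $N$ choose $R_N$ so that $\sigma_N=\min\bigl(1,(R_N-|z|)^+\bigr)\sigma$ has mass $N$. Then $\sigma_N\to\sigma$ vaguely. Lemma~\ref{lem:balanced} and Proposition~\ref{prop:compact} produce a division space with first intensity $\sigma$. This completes the proof of Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{thm:limits}}
(a)$\Rightarrow$(c). By Proposition~\ref{prop:compact} and Theorem~\ref{main}, every subsequence has a further subsequence along which suitable equivalent kernels converge to $K_\sigma$. Locally uniform convergence is metrizable, so the distance from $K_\sigma$ to the equivalence class of $K_n$ tends to $0$. Choosing representatives with $K_n\to K_\sigma$, we also get $\mu_n=\sigma_n/K_n\to\mu_\sigma$.

(c)$\Rightarrow$(b). For a continuous, compactly supported $0\leq\psi\leq1$,
\[
 \mathbb E\prod_{\lambda\in\Lambda_n}(1-\psi(\lambda))=\sum_{k\geq0}\frac{(-1)^k}{k!}\int\det\bigl(K_n(z_i,z_j)\bigr)\prod_{i=1}^k\psi(z_i)\,d\mu_n(z_i).
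\]
Each term converges to the corresponding one for $\Lambda_\sigma$. By Hadamard's inequality the $k$-th term is at most $(\int\psi\,d\sigma_n)^k/k!$ in modulus. Hence the Laplace functionals converge.

(b)$\Rightarrow$(a). For $\psi$ as above, the variable $\sum_{\lambda\in\Lambda_n}\psi(\lambda)$ has mean $\int\psi\,d\sigma_n$, and its variance is at most its mean. These variables converge in law, so Chebyshev's inequality forces the means to be bounded. The variables are then bounded in $L^2$, and their means converge to $\int\psi\,d\sigma$. \qed

\subsection{Proof of Corollaries~\ref{cor:Fock} and \ref{cor:balanced}}
A Fock space is a division space whose first intensity has total mass equal to the dimension. A polynomially bounded density satisfies \eqref{eq:tame}, so the first part of Corollary~\ref{cor:Fock} follows from Theorem~\ref{main}. For a doubling weight, the first intensity of $\Lambda_\phi$ is $\simeq\rho^{-2}dm$ \cite[Lemma 21]{MMOC}, and $\jap z^{-L}\lesssim\rho(z)\lesssim\jap z$ for some $L$ \cite[Section 2]{MMOC}. This measure is therefore tame, and Theorem~\ref{main} applies again.

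For Corollary~\ref{cor:balanced}, let $\lambda_N=\sqrt{\pi Ng(z_0)}$. The polynomial ensemble $\lambda_N(\Lambda_N-z_0)$ has first intensity
\[
 \frac{g(z_0+z/\lambda_N)}{\pi g(z_0)}\,dm(z),
\]
which tends vaguely to $m/\pi$ because $z_0$ is a Lebesgue point. This is the first intensity of the classical Fock space, whose kernel is $e^{z\bar w}$ and whose process is the infinite Ginibre process. Theorem~\ref{thm:limits}(b) gives the convergence in law.

The function $\Delta\log K(z)$ is the same for equivalent spaces. So Theorem~\ref{thm:limits}(c) gives $\lambda_N^{-2}\Delta\log K_N(z_0)\to4$, that is, $g_N(z_0)\to g(z_0)$. By dominated convergence $\int(g-g_N)^+dm\to0$. Since $\int g_N\,dm=(N-1)/N\to\int g\,dm$, we conclude that $g_N\to g$ in $L^1(\C)$. \qed

\end{document}
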